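\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Unrectifiable Poincar\'e spaces with normed tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{Osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\spt}{\operatorname{spt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
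We show that a doubling space with a weak $1$-Poincar\'e inequality can have the same normed space as its unique tangent at every point, and still be purely unrectifiable. In fact, a normed space $E$ of dimension $n\geq 2$ is the unique tangent of such a space of analytic dimension one if and only if the unit ball of $E$ has a facet. The examples are geodesic metrics on $\R^n$, and for $n\geq 3$ the measure is Lebesgue measure. In dimension two, having $E$ as the unique tangent forces rectifiability exactly when $E$ is strictly convex.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,\mu)$ be a \emph{PI space}. In this paper, this means that $(X,d)$ is complete, $\mu$ is doubling, and there are $C,\lambda\geq 1$ such that
\begin{equation}\label{PI}
\fint_{B}|u-u_B|\,d\mu\leq Cr\fint_{\lambda B}g\,d\mu
\end{equation}
whenever $B$ is a ball of radius $r$, $u$ is locally integrable, and $g$ is an upper gradient of $u$. Such a space has two kinds of infinitesimal models. The first are its \emph{tangents} at $p\in X$, that is, the pointed Gromov--Hausdorff limits of $(X,d/r_i,p)$ with $r_i\to 0$. The second come from the charts discovered by Cheeger \cite{Ch}.

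\begin{definition}[Charts]
A Borel set $U\subset X$ and a Lipschitz map $\varphi\colon X\to\R^k$ form a \emph{$k$-dimensional chart} if, for every Lipschitz $u\colon X\to\R$ and almost every $p\in U$, there is a unique linear functional $Du(p)$ with
\[
u(q)-u(p)=Du(p)\big(\varphi(q)-\varphi(p)\big)+o(d(p,q)).
\]
The space has \emph{analytic dimension $k$} if countably many such charts cover almost all of it.
\end{definition}

We call $X$ \emph{rectifiable} if almost all of it is covered by countably many Borel sets which embed bi-Lipschitzly into Euclidean spaces, and \emph{purely unrectifiable} if every such set is null. Under a strong form of rectifiability the two models agree, see Gigli and Pasqualetto \cite{GP}. In the Heisenberg group and in the Laakso spaces \cite{La} they do not, but there the reason is visible in the tangents, which are not vector spaces. This leaves the following problem.

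\begin{question}\label{Q}
Suppose that a PI space has an $n$-dimensional normed space as its unique tangent almost everywhere. Must it have analytic dimension $n$? Must it be rectifiable?
\end{question}

We have not seen Question \ref{Q} printed in exactly this form, but the available rectifiability criteria stop just short of it. Bate \cite{Ba} derives rectifiability from normed tangents when the lower and upper $n$-densities are positive and finite. David \cite{Da} and Bate and Li \cite{BL} assume density bounds together with $n$-dimensional charts. Density bounds are also assumed in the recent theorem of Magnabosco and Rossi \cite[Theorem 1.2]{MR} on the rectifiability of $\mathsf{CD}(K,N)$ spaces with unique tangents. One might hope that \eqref{PI} can replace these bounds, because it excludes the obvious counterexamples, the slowly snowflaked copies of $\R^n$.

We show that the answer to Question \ref{Q} is negative for every $n\geq 2$, and we determine exactly when the analytic dimension can drop to one. A \emph{facet} of an $n$-dimensional convex body is a face of dimension $n-1$.

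\begin{thm}\label{main}
Let $E$ be a normed space of dimension $2\leq n<\infty$. There is a PI space of analytic dimension one whose unique tangent is almost everywhere $E$ if and only if the unit ball of $E$ has a facet.
\end{thm}

The condition holds for all polyhedral norms, so the tangents can be arbitrarily close to Euclidean space. The construction also produces the intermediate analytic dimensions.

\begin{definition}[Tilting]\label{tilt}
A normed space $E$ \emph{tilts over} a normed space $F$ if there are linear coordinates $E=\R^k\times\R^l$, with $k,l\geq 1$, in which the projections
\[
P_a(x,z)=(x,x_1a),\qquad a\in[-1,1]^l,
\]
all have norm one, and $F$ is $\R^k$ with the norm $\|x\|_F=\|(x,0)\|$.
\end{definition}

A space whose unit ball has a facet tilts over $\R$. The space $F\oplus_\infty G$ tilts over $F$ for all non-trivial finite-dimensional $F$ and $G$, see Section \ref{reduction}.

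\begin{thm}\label{examples}
Suppose that $E$ tilts over $F$, and let $n=\dim E$. There are a geodesic metric $d$ on $\R^n$, inducing the usual topology, and a measure $\mu$ with the following properties.
\begin{itemize}
\item[(E1)] $(\R^n,d,\mu)$ is a PI space.
\item[(E2)] Its unique tangent at every point is $E$.
\item[(E3)] The map $\pi(x,z)=x$ is a chart on all of $\R^n$, and $\Lip u=\|Du\|_{F^*}$ almost everywhere for every Lipschitz function $u$.
\item[(E4)] The space is purely unrectifiable.
\item[(E5)] If $n\geq 3$, then $\mu$ is Lebesgue measure, and every measured tangent is $E$ with a Haar measure. Moreover, given $h\colon(0,\infty)\to(0,1]$ with $h(0+)=0$, one can arrange that
\[
h(r)r^n\lesssim\mu(B(p,r))\lesssim r^n,\qquad p\in\R^n,\ r>0.
\]
\end{itemize}
\end{thm}

By (E5), positivity of the lower density cannot be relaxed to any rate of decay, even in the presence of \eqref{PI}. For planes, we can say precisely which norms admit counterexamples.

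\begin{thm}\label{plane}
Let $E$ be a normed plane. Every PI space whose unique tangent is almost everywhere $E$ is rectifiable if and only if $E$ is strictly convex.
\end{thm}

\begin{remark}
The closest earlier examples known to us are the analytically one-dimensional PI spaces of Laakso \cite{La}, Cheeger and Kleiner \cite{CK}, and Kleiner and Schioppa \cite{KS}, and the non-smooth sub-Riemannian manifolds of non-integer dimension of Eriksson-Bique and Le Donne \cite{EL}. The new feature here is (E2). If $F$ is Euclidean, for instance if $k=1$, then our space is infinitesimally Hilbertian although none of its tangents is; compare \cite{LPR}. We do not classify the norms which force rectifiability when $n\geq 3$. We also claim no curvature bound for the examples, so they do not decide whether $\mathsf{CD}(K,N)$ spaces are rectifiable.
\end{remark}

Section \ref{background} lists the results that we quote. Section \ref{onlyif} contains the shorter ``only if'' part of Theorem \ref{main}.

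The main work is the proof of Theorem \ref{examples} in Section \ref{construction}. Starting from $E$, we make the $z$-directions more and more expensive, so slowly that the tangents do not notice. To keep \eqref{PI}, we reroute the constant vector fields along the cheap directions, without creating divergence or large congestion. As in the work of F\"assler and Orponen \cite{FO}, the Poincar\'e inequality is derived from $1$-currents with a mass bound, and no curves have to be exhibited. The rerouting is a lamination of the kind used in convex integration, see \cite{MS}, and \cite{CGSW} for divergence-free fields. Preserving a length metric by means of a thin network of curves is a familiar device in homogenisation, compare \cite{BBF}. Theorem \ref{plane} is deduced in Section \ref{final}.

\subsection{Basic notation}
Balls $B(p,r)$ are open, and $u_B$ is the mean of $u$ over $B$. The closed unit ball of $E$ is $B_E$, and $\|\cdot\|$ denotes both the norm of $E$ and the associated operator norm. The Lebesgue measure of $S\subset\R^n$ is $|S|$, and \emph{periodic} means $\Z^n$-periodic. We write
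\[
\Lip u(p)=\limsup_{q\to p}\frac{|u(q)-u(p)|}{d(p,q)},
\]
which is an upper gradient of $u$ when $u$ is Lipschitz. In Section \ref{construction}, the constants implied by $\lesssim$ and $\sim$ depend only on $E$ and its coordinates.

\section{Background on charts and tangents}\label{background}

Everything in this section is known. A \emph{blow-up} of a Lipschitz map $\varphi$ at $p$ is a limit of $(\varphi-\varphi(p))/r_i$, defined on the corresponding tangent. In a complete doubling space, every sequence $r_i\to0$ has a subsequence along which both limits exist.

\begin{thm}[{\cite[Theorems 3.7, 4.38 and 6.1]{Ch}}]\label{cheeger}
Let $X$ be a PI space with more than one point. Then countably many charts of positive dimension cover almost all of $X$. If $u$ is Lipschitz, then $\Lip u$ is its minimal $2$-weak upper gradient, and for almost every $p$,
\begin{equation}\label{harmonic}
\lim_{r\to0}\ \inf_\psi\fint_{B(p,r)}\big[(\Lip(u+\psi))^2-(\Lip u)^2\big]\,d\mu=0,
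\end{equation}
where $\psi$ ranges over the Lipschitz functions compactly supported in $B(p,r)$.
\end{thm}

\begin{thm}[\cite{CKS}]\label{submetry}
Let $(U,\varphi)$ be a $k$-dimensional chart in a PI space. For almost every $p\in U$ there is a norm on $\R^k$ for which every blow-up $\varphi_\infty$ of $\varphi$ at $p$ is a metric submersion: it maps each closed ball $\bar B(y,R)$ onto $\bar B(\varphi_\infty(y),R)$.
\end{thm}

\begin{thm}[{\cite[Theorems 2 and 3]{Ke}}]\label{keith}
In a complete doubling space, \eqref{PI} for Lipschitz functions and their continuous upper gradients implies \eqref{PI} in general, quantitatively. A complete pointed measured Gromov--Hausdorff limit of PI spaces with uniform constants is a PI space.
\end{thm}

If $p$ is a density point of a set $S$ with respect to a doubling measure, then
\begin{equation}\label{density}
\dist(q,S)=o(d(p,q))\qquad\text{as }q\to p.
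\end{equation}
We use two consequences for a Lipschitz function $u$. First, $\Lip u=0$ almost everywhere on $\{u=0\}$. Second, for almost every $p$, all blow-ups of $u$ at $p$ are $\Lip u(p)$-Lipschitz. For the latter, apply \eqref{density} to the sets, given by the theorems of Lusin and Egorov, on which $\Lip u$ is continuous and the upper limit defining it is uniform.

\section{One-dimensional charts imply facets}\label{onlyif}

The ``only if'' part of Theorem \ref{main} does not require uniqueness of the tangent.

\begin{prop}\label{facet}
Let $(U,\varphi)$ be a one-dimensional chart in a PI space. For almost every $p\in U$ the following holds: if a normed space $E$ of dimension $n\geq2$ is a tangent at $p$, then $B_E$ has a facet.
\end{prop}

\begin{proof}
The idea is that, without a facet, one can add an oscillation to $\varphi$ at almost no cost in the Lipschitz constant. In a one-dimensional chart the oscillation then has a small gradient, which \eqref{PI} forbids.

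Write $\ell=\Lip\varphi$. By the uniqueness of differentials, $\ell>0$ almost everywhere on $U$. Let $p\in U$ be a density point of $U$ and a Lebesgue point of $\ell$, at which \eqref{harmonic} holds for $\varphi$ and all blow-ups of $\varphi$ are $\ell(p)$-Lipschitz. We normalise $\ell(p)=1$.

Choose $r_i\to0$ giving the tangent $E$ and a blow-up $\varphi_\infty\colon E\to\R$. Let $\theta$ be the derivative of $\varphi_\infty$ at some point $e$ of differentiability, so that $\|\theta\|_{E^*}\leq1$. Zooming in at $e$ and taking a diagonal sequence, we find balls $B_i=B(p_i,\sigma_i)$ such that $(X,d/\sigma_i,p_i)\to E$, the functions $\varphi_i=(\varphi-\varphi(p_i))/\sigma_i$ converge to $\theta$, and
\begin{equation}\label{goodballs}
\begin{gathered}
\frac{\mu(B_i\setminus U)}{\mu(B_i)}\to0,\qquad \fint_{B_i}|\ell-1|\,d\mu\to0,\\
\inf_\psi\fint_{B_i}\big[(\Lip(\varphi+\psi))^2-\ell^2\big]\,d\mu\to0,
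\end{gathered}
\end{equation}
where $\psi$ is compactly supported in $B_i$. Indeed, for a fixed ratio $\sigma_i/r_i$, the ball $B_i$ lies in a ball of comparable measure centred at $p$, so \eqref{goodballs} holds. It persists if the ratio tends to zero slowly enough. From now on we use the metric $d/\sigma_i$.

Suppose that $B_E$ has no facet. Then the possibly empty face $\{v\in B_E:\theta(v)=1\}$ spans a proper subspace, so it is annihilated by a functional $y$ of norm one. Fix a smooth $\chi\colon E\to[0,1]$ which equals $1$ on $\frac12B_E$ and vanishes outside $\frac34B_E$. For small $\eta>0$, put
\[
b=\eta\,\chi\sin(y/\eta).
\]
Then $|\partial_vb|\leq C\eta+|y(v)|$ for $v\in B_E$. On the compact set $\{v\in B_E:|y(v)|\geq\eta\}$, the maximum of $\theta$ is less than $1$. Hence, for sufficiently small $\epsilon=\epsilon(\eta)>0$, the function $\theta+\epsilon b$ is $(1+C\epsilon\eta)$-Lipschitz. Here and below, $C$ and $c$ are positive constants independent of $\eta$ and $\epsilon$.

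Transplanting this function to finer and finer nets and using McShane's extension, we obtain $(1+2C\epsilon\eta)$-Lipschitz functions $f_i$ on $X$ which converge to $\theta+\epsilon b$. The differences $v_i=f_i-\varphi_i$ converge to $\epsilon b$, so the supremum $\alpha_i$ of $|v_i|$ over $B_i\setminus\frac78B_i$ tends to zero. Set
\[
\psi_i=\sgn(v_i)\,(|v_i|-\alpha_i)_+\ \text{ on }B_i,\qquad\psi_i=0\ \text{ elsewhere}.
\]
These functions are uniformly Lipschitz, are compactly supported in $B_i$, and converge to $\epsilon b$.

Let $w_i=\ell\,D\psi_i$ on $U$, with the differential taken relative to $\varphi_i$, and let $w_i=0$ off $U$. Almost everywhere on $U$,
\[
\Lip\psi_i=|w_i|\qquad\text{and}\qquad\Lip(\varphi_i+t\psi_i)=|\ell+tw_i|.
\]
On the open set $\{\psi_i\neq0\}$, the function $\varphi_i+\psi_i-f_i$ is locally constant. On its complement, $w_i=0$ almost everywhere. Therefore
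\[
w_i\leq2C\epsilon\eta+|\ell-1|\qquad\text{almost everywhere}.
\]
On the other hand, \eqref{goodballs} gives $\liminf_i\fint_{B_i}(2tw_i+t^2w_i^2)\,d\mu\geq0$ for each $t>0$. Dividing by $t$ and letting $t\to0$, we get $\liminf_i\fint_{B_i}w_i\,d\mu\geq0$. Since $|w_i|=2(w_i)_+-w_i$, it follows that
\begin{equation}\label{smallgrad}
\limsup_{i\to\infty}\fint_{B_i}\Lip\psi_i\,d\mu\leq4C\epsilon\eta.
\end{equation}

For large $i$, every ball $B'$ of radius $10\eta$ centred in $\frac14B_i$ contains two balls of radius $\eta/4$ on which $\psi_i\geq\epsilon\eta/2$ and $\psi_i\leq-\epsilon\eta/2$, respectively. By doubling and \eqref{PI}, $\fint_{\lambda B'}\Lip\psi_i\,d\mu\geq c\epsilon$. We sum over a maximal disjoint family of the balls $\lambda B'$, which lie in $B_i$ when $\eta$ is small. Using doubling again, we get $\fint_{B_i}\Lip\psi_i\,d\mu\geq c\epsilon$. For small $\eta$ this contradicts \eqref{smallgrad}.
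\end{proof}

\section{From facets to unrectifiable PI spaces}\label{construction}

\subsection{A reduction}\label{reduction}

\begin{proof}[Proof of the ``if'' part of Theorem \ref{main}, assuming Theorem \ref{examples}]
Let $x$ be the functional which equals $1$ on a facet of $B_E$. Complete it to coordinates $(x,z)$ in which the facet contains $\{1\}\times[-1,1]^{n-1}$. Then $\|P_a(x,z)\|=|x|\leq\|(x,z)\|$, so $E$ tilts over $\R$. Now use (E1)--(E3).
\end{proof}

Similarly, $F\oplus_\infty G$ tilts over $F$: scale the coordinates of $G$ so that $\|x_1a\|_G\leq\|x\|_F$ for $a\in[-1,1]^l$.

The rest of the section proves Theorem \ref{examples}. We fix coordinates as in Definition \ref{tilt}, a function $h$ as in (E5), and the numbers
\[
s=\tfrac1{10},\qquad\epsilon_j=\tfrac1{j+10},\qquad 0<\kappa\leq\tfrac1{100}.
\]
The value of $\kappa$ is chosen at the end of Section \ref{s:PI}. No implicit constant depends on it.

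\subsection{Building blocks}

In the next lemma, $T^\pm$ will shrink the unit ball, $I\pm S$ will reroute a flow, and $\rho^\pm$ will change the measure. The matrix $R^\pm$ records the flow per unit measure, relative to the new unit ball.

\begin{lemma}\label{algebra}
There are numbers $\rho^\pm\in[\frac12,\frac32]$ with $\rho^++\rho^-=2$, singular matrices $S_m$, and points $a_m^\pm\in[-1,1]^l$, for $m\geq0$, with the following property. If
\[
T_m^\pm=(1-s)I+sP_{a_m^\pm}\qquad\text{and}\qquad R_m^\pm=(\rho^\pm T_m^\pm)^{-1}(I\pm S_m),
\]
then $\|R_{m'}^\pm\cdots R_{m+1}^\pm R_m^\pm\|\lesssim1$ for all $m\leq m'$ and all choices of signs. If $n\geq3$, then $\rho^\pm=1$.
\end{lemma}

\begin{proof}
Note that $T_m^\pm(v,w)=(v,(1-s)w+sv_1a_m^\pm)$.

Let $n\geq3$. Write $e_1$ for the first basis vector of $\R^k$, and $e'_1,\dots,e'_l$ for the basis of $\R^l$. With $i\equiv m\pmod l$, put
\[
\rho^\pm=1,\qquad a_m^\pm=\pm e'_i,\qquad S_m(v,w)=(s^{-1}w_ie_1,\,sv_1e'_i).
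\]
The rank of $S_m$ is $2<n$, and
\[
R_m^\pm(v,w)=\Big(v\pm s^{-1}w_ie_1,\ \frac{w-w_ie'_i}{1-s}\Big).
\]
Any $l$ consecutive factors annihilate the second component, and all further factors act as the identity.

Let $n=2$. Put
\[
\rho^\pm=1\pm\tfrac12,\qquad a_m^+=\tfrac13,\qquad a_m^-=-1,\qquad S_m(v,w)=\tfrac12(v+w/s)\,(1,s).
\]
Then $(I\pm S_m)(1,0)=\rho^\pm(1,sa_m^\pm)$, so $R_m^\pm$ fixes $(1,0)$. As $S_m$ is a projection of rank one, $\det(I+S_m)=2$ and $\det(I-S_m)=0$. Thus $R_m^+$ and $R_m^-$ are upper triangular, with diagonals $(1,\frac{80}{81})$ and $(1,0)$, and their products are bounded.
\end{proof}

\begin{lemma}\label{model}
For each $m\geq0$ there are a compact convex polytope $H_m$ and a matrix field $\Gamma_m$ on $\R^n$ such that:
\begin{itemize}
\item[(a)] $H_m$ is the closure of a finite union of disjoint open simplices. Each simplex has a sign, and the two signs occupy equal volumes.
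\item[(b)] $\Gamma_m=I$ outside $H_m$. On a simplex of sign $\pm$, the field $\Gamma_m$ is constant and $\|\Gamma_m-(I\pm S_m)\|\leq2^{-m}$.
\item[(c)] For every $\xi\in\R^n$, the vector field $\Gamma_m\xi$ is divergence-free on $\R^n$ in the sense of distributions.
\end{itemize}
\end{lemma}

\begin{proof}
Choose linear coordinates $y$ in which the range of $S_m$ lies in $\{y_n=0\}$, and let $\nu$ be the last basis vector. For small $\eta>0$, let
\[
\psi=\Big(1-|y_n|-\eta\sum_{i<n}|y_i|\Big)_+,\qquad
\Gamma_m\xi=\xi+(\partial_{S_m\xi}\psi)\,\nu-(\partial_\nu\psi)\,S_m\xi.
\]
Property (c) holds because distributional derivatives commute. Let $H_m=\spt\psi$, cut it along the coordinate hyperplanes, and give each simplex the sign of $y_n$. On the simplices, $\partial_\nu\psi=-\sgn y_n$ and $\partial_{S_m\xi}\psi=O(\eta\|\xi\|)$. This gives (a) and (b).
\end{proof}

A \emph{Finsler structure} will be a continuous periodic family $N(p,\cdot)$ of norms on $\R^n$. Its distance $d_N$ is the infimum of the $N$-lengths of polygonal paths. This distance is geodesic and comparable to the Euclidean one.

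\begin{lemma}\label{network}
Let $N$ be a Finsler structure and $0<\delta<1$. There is a closed periodic null set $\Lambda$ such that every Finsler structure $N'$ with $N'\leq2N$ everywhere and $N'=N$ on $\Lambda$ satisfies
\[
1+d_{N'}\leq(1+\delta)(1+d_N).
\]
\end{lemma}

\begin{proof}
Put $\eta=\delta/7$, and choose a lattice containing $\Z^n$ which is $\eta$-dense for $d_N$. Join any two lattice points at distance at most $3$ by a polygonal path whose $N$-length exceeds their distance by at most $\eta$. Make these choices periodically, and let $\Lambda$ be the union of the paths. It is a locally finite union of segments, so it is closed, and it is null because $n\geq2$.

If $d_N(p,q)\leq1$, then passing through nearby lattice points gives $d_{N'}(p,q)\leq d_N(p,q)+7\eta$. In general, cut a $d_N$-geodesic into at most $1+d_N(p,q)$ pieces of length at most $1$.
\end{proof}

\subsection{The construction}

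We build a nested family of open \emph{cells}. Each cell $Q$ has a generation, an invertible matrix $A_Q$, and a weight $\rho_Q$. The only cell of generation $0$ is $\R^n$, with matrix $I$ and weight $1$.

A \emph{block in} a cell $Q$ of generation $m$ is a set $H=p+\sigma A_QH_m\subset Q$ with $\sigma>0$. When $H$ is inserted, its open simplices $Q'$ become cells of generation $m+1$, with parent $\widehat{Q'}=Q$ and
\[
A_{Q'}=A_QT_m^\pm,\qquad\rho_{Q'}=\rho_Q\rho^\pm,
\]
according to their signs. The rest of $H$ is its \emph{skeleton}. The field
\[
\Gamma_H(q)=A_Q\,\Gamma_m\big(\sigma^{-1}A_Q^{-1}(q-p)\big)A_Q^{-1}
\]
again takes constant vectors to divergence-free fields.

At \emph{stage $j$} we will have a periodic family of blocks, finite modulo $\Z^n$, in which different blocks in the same cell are disjoint. In particular, all skeletons are pairwise disjoint. For every cell $Q\neq\R^n$ we will also have a continuous function $t_{Q,j}\colon\R^n\to[0,1]$, compactly supported in $Q$ and equal to $1$ on the blocks in $Q$. These are chosen periodically, and we put $t_{\R^n,j}\equiv1$. At stage $0$ there are no blocks.

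Let $Q_j(p)$ be the smallest cell containing $p$ at stage $j$, and define
\[
L_j=I+\sum_{Q\neq\R^n}t_{Q,j}\,(A_Q-A_{\widehat Q}),\qquad
N_j(p,\xi)=\|L_j(p)^{-1}\xi\|,\qquad\rho_j(p)=\rho_{Q_j(p)}.
\]
Write $d_j=d_{N_j}$ and $d\mu_j=\rho_j\,dp$. The field $L_j$ is continuous. It equals $I$ where $Q_j(p)=\R^n$. If $Q=Q_j(p)\neq\R^n$, the sum telescopes to
\[
L_j(p)=A_{\widehat Q}\,\big((1-ts)I+tsP_a\big),\qquad t=t_{Q,j}(p),
\]
where $a\in[-1,1]^l$ depends only on $Q$. Since $P_a$ is a projection, raising $t$ to $t'\leq1$ multiplies this matrix on the right by
\[
W=(1-\alpha)I+\alpha P_a,\qquad\alpha=\frac{(t'-t)s}{1-ts}\leq\frac{t'-t}9.
\]
Here the tilting hypothesis enters. As $\|P_a\|=1$ and $W^{-1}=(I-\alpha P_a)/(1-\alpha)$, we have
\begin{equation}\label{W}
\|W\|\leq1\qquad\text{and}\qquad\|W^{-1}\|\leq1+(t'-t).
\end{equation}
In particular $\|L_j\|\leq1$, and the choice $t'=1$ gives
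\begin{equation}\label{frame}
\tfrac12\|A_Q^{-1}\xi\|\leq N_j(p,\xi)\leq\|A_Q^{-1}\xi\|,\qquad Q=Q_j(p).
\end{equation}

\emph{Step $j$}, which leads from stage $j$ to stage $j+1$, has three parts.

\smallskip
\emph{Choosing a scale.} Put $r_0=\infty$. For $j\geq1$, choose $0<r_j\leq\min\{1,r_{j-1}/2\}$ so small that $h\leq\min\det L_j$ on $(0,r_j]$, and
\begin{equation}\label{scale}
\|L_j(q)^{-1}L_j(p)\|\leq1+\epsilon_j\quad\text{and}\quad\rho_j(p)\leq3\rho_j(q)\qquad\text{if }\|p-q\|\leq6r_j.
\end{equation}
The last inequality can be arranged because a short segment meets at most one skeleton. These properties hold trivially for $j=0$. Put $\delta_j=\kappa\epsilon_j\min\{1,r_j\}/10$.

\smallskip
\emph{Shrinking the unit balls.} Let $\Lambda_j$ be the set given by Lemma \ref{network} for $N_j$ and $\delta_j$. Choose a continuous periodic $\chi_j\colon\R^n\to[0,1]$ which vanishes near $\Lambda_j$ and near all existing skeletons, and which equals $1$ on an open set occupying measure at least $1-2^{-j}$ in the unit cube. For each existing cell, put
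\[
t_{Q,j+1}=\min\{1,\ t_{Q,j}+\epsilon_j\chi_j\mathbf 1_Q\}.
\]

\smallskip
\emph{Inserting blocks.} For each existing cell $Q$, let $O_{Q,j}$ be the interior of $\{t_{Q,j+1}=1\}$ with the existing blocks in $Q$ removed. By the Vitali covering theorem, we may insert finitely many disjoint blocks in $Q$ which lie in $O_{Q,j}$, cover at least half of its volume, and have $d_j$-diameter at most $\delta_j$. For $Q=\R^n$ we do this in the open unit cube. We extend all choices periodically. For the new cells we put $t_{Q,j+1}=0$.

\smallskip
By \eqref{W},
\begin{equation}\label{slow}
N_j\leq N_{j+1}\leq(1+\epsilon_j)N_j,
\end{equation}
and $N_{j+1}=N_j$ on $\Lambda_j$. Let $d=d_\infty=\lim_jd_j$. Since $\sum_{i\geq j}\delta_i\leq2\delta_j$ for $j\geq1$, Lemma \ref{network} yields
\begin{equation}\label{tail}
d_j\leq d_J\leq(1+4\delta_j)d_j+4\delta_j,\qquad1\leq j\leq J\leq\infty.
\end{equation}
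So $d_j\to d$ locally uniformly, and $d(p,q)\geq d_0(p,q)=\|p-q\|$. It follows that $d$ is proper, induces the usual topology, and is geodesic.

The measures $\mu_j$ and $\mu_{j+1}$ agree outside the blocks inserted in step $j$, and they give each of these blocks the same mass. As $\sum\delta_j<\infty$, the $\mu_j$ converge weakly to a periodic measure $\mu$. If $n\geq3$, all these measures are Lebesgue measure.

\begin{lemma}\label{generic}
For $\mu$-almost every $p$ there is $\gamma(p)\in\R^l$ such that $L_j(p)\to P_{\gamma(p)}$.
\end{lemma}

\begin{proof}
We work modulo $\Z^n$, so that $\mu$ is a probability measure. Fix a cell $Q$. By Borel--Cantelli, Lebesgue almost every $p\in Q$ satisfies $\chi_j=1$ near $p$ for all large $j$. Since $\sum\epsilon_j=\infty$, eventually $t_{Q,j}=1$ near $p$. Such a point either lies in a block in $Q$, or lies in $O_{Q,j}$ for all large $j$. But $\sum_j|O_{Q,j}|\leq2|Q|$, because the blocks in $Q$ are disjoint. Hence these blocks cover Lebesgue almost all of $Q$.

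By induction, the cells of any fixed generation satisfy $\sum\rho_Q|Q|=1$. If $K$ is a finite union of blocks in $Q$, then $K$ is compact and $\mu_J(K)=\rho_Q|K|$ for large $J$. Thus $\mu(K)\geq\rho_Q|K|$, and so $\mu(Q)\geq\rho_Q|Q|$. Consequently, $\mu$-almost every $p$ lies in a cell of each generation $m$.

The matrices of these cells have the form
\[
(v,w)\mapsto(v,\ v_1\gamma_m+(1-s)^mw),\qquad|\gamma_{m+1}-\gamma_m|_\infty\leq s(1-s)^m.
\]
They converge to $P_{\gamma(p)}$, where $\gamma(p)=\lim\gamma_m$. So does $L_j(p)$, which is a convex combination of two consecutive ones.
\end{proof}

\subsection{Balls and tangents}\label{s:balls}

Fix $J\leq\infty$, a point $p$, and a radius $r>0$. Balls in this subsection refer to $d_J$. Let $j$ be the largest integer with $j\leq J$ and $r\leq r_j$, and put
\[
j^+=\min\{j+1,J\},\qquad A=L_j(p),\qquad|\xi|_A=\|A^{-1}\xi\|,\qquad\Omega=\{q:|q-p|_A\leq3r\}.
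\]
A block is \emph{small} if it is inserted in a step $i$ with $j^+\leq i<J$.

\begin{lemma}\label{balls}
We have $B(p,\frac52r)\subset\Omega$, and for $q,q'\in\Omega$,
\begin{equation}\label{flat}
(1+\epsilon_j)^{-1}|q-q'|_A\leq d_J(q,q')\leq(1+\epsilon_j)^3|q-q'|_A+\kappa\epsilon_jr.
\end{equation}
Small blocks have $d_J$-diameter at most $\kappa r$.
\end{lemma}

\begin{proof}
On the convex set $\Omega'=\{q:|q-p|_A\leq6r\}$ we have $\|q-p\|\leq6r_j$. By \eqref{scale}, the norms $N_j(q,\cdot)$ and $|\cdot|_A$ therefore agree there up to the factor $1+\epsilon_j$. A path from $q$ to $q'$ which leaves $\Omega'$ has $|\cdot|_A$-length at least $6r\geq|q-q'|_A$ inside $\Omega'$. Since $d_J\geq d_j$, this proves the lower bound. Similarly, a path from $p$ which leaves $\Omega$ has $N_j$-length at least $3r/(1+\epsilon_j)>\frac52r$.

The segment gives $d_j(q,q')\leq(1+\epsilon_j)|q-q'|_A$, which finishes the proof if $j=J$. If $j<J$, then $r>r_{j+1}$, so $4\delta_{j+1}\leq\min\{\epsilon_j,\kappa\epsilon_jr\}$. The upper bound now follows from \eqref{slow} and from \eqref{tail} with $j+1$ in place of $j$. Finally, by \eqref{tail}, a small block from step $i$ has $d_J$-diameter at most $6\delta_i\leq\kappa r$.
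\end{proof}

\begin{proof}[Proof of \textup{(E2)} and \textup{(E5)}]
Take $J=\infty$. As $r\to0$, we have $j\to\infty$ and $\epsilon_j\to0$. By Lemma \ref{balls}, the map $\zeta\mapsto p+rA\zeta$ from $3B_E$ to $(\R^n,d/r)$ changes distances by $O(\epsilon_j)$, and its image contains the unit ball around $p$. Applying this with $Rr$ in place of $r$, for every fixed $R$, gives (E2).

These maps are affine, so they carry Lebesgue measure to a multiple of itself. For $n\geq3$, this identifies the measured tangents. Moreover, $|B(p,r)|\sim r^n\det A$ and $h(r)\leq\det A\leq1$.
\end{proof}

Now let $J<\infty$. The maximal small blocks are pairwise disjoint. Each has the same mass for $\mu_J$ and $\mu_{j^+}$, and the two measures agree outside them. On $\Omega$ we have $\rho_{j^+}\sim\rho_j(p)$, by \eqref{scale}. Hence
\begin{equation}\label{saturated}
\int f\,d\mu_J\sim\rho_j(p)\int f\,dq
\end{equation}
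whenever $f\geq0$ vanishes outside $\Omega$ and is constant on each maximal small block.

Let $q\in B(p,r)$ and $10\kappa\leq\tau\leq1$. For a set $Y$, write $Y^*$ for its union with all the maximal small blocks that it meets. Lemma \ref{balls} gives
\begin{equation}\label{sandwich}
\begin{aligned}
\{|\cdot-q|_A\leq\tau r/4\}^*&\subset B(q,\tau r),\\
B(q,\tau r)^*&\subset\Omega\cap\{|\cdot-q|_A\leq2\tau r\}.
\end{aligned}
\end{equation}
By \eqref{saturated}, it follows that
\begin{equation}\label{volume}
\mu_J(B(q,\tau r))\sim\rho_j(p)\,(\det A)\,(\tau r)^n.
\end{equation}
Taking $q=p$ and $\tau\in\{\frac12,1\}$, we see that the spaces $(\R^n,d_J,\mu_J)$ are doubling with a constant independent of $J$ and $\kappa$.

\subsection{Flows and the Poincar\'e inequality}\label{s:PI}

We keep the notation of Section \ref{s:balls}, with $J<\infty$. A constant vector field may have huge $N_J$-length. The next lemma repairs this inside the small blocks.

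\begin{lemma}\label{flow}
For every $\xi\in\R^n$ there is a bounded divergence-free field $V$ such that $V=\xi$ outside the small blocks, $(V-\xi)\mathbf 1_H$ is divergence-free for each maximal small block $H$, and
\begin{equation}\label{congestion}
N_J(q,V(q))\lesssim\frac{\rho_J(q)}{\rho_{j^+}(q)}\,N_{j^+}(q,\xi)\qquad\text{for almost every }q.
\end{equation}
\end{lemma}

\begin{proof}
Start from $V=\xi$. Go through the small blocks $H$ in the order of their insertion, each time replacing $V$ by $\Gamma_HV$. The block $H$ is connected and misses the other skeletons, so $V$ is constant on $H$ just before the replacement. The change is therefore divergence-free and supported in $H$. This proves everything except \eqref{congestion}.

Let $q$ lie on no skeleton, and let $Q^m\supset\dots\supset Q^{m'}$ be the cells from $Q_{j^+}(q)$ down to $Q_J(q)$, indexed by generation. If $H$ is the block in $Q^i$ which contains $q$, then Lemma \ref{model}(b) gives
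\[
\frac{\rho_{Q^i}}{\rho_{Q^{i+1}}}\,A_{Q^{i+1}}^{-1}\Gamma_H(q)A_{Q^i}=R_i^\pm+Z_i,\qquad\|Z_i\|\lesssim2^{-i}.
\]
Consequently,
\[
\frac{\rho_{j^+}(q)}{\rho_J(q)}\,A_{Q^{m'}}^{-1}V(q)=(R_{m'-1}^\pm+Z_{m'-1})\cdots(R_m^\pm+Z_m)\,A_{Q^m}^{-1}\xi.
\]
Let $C\geq1$ be the bound from Lemma \ref{algebra}. Expanding the product shows that its norm is at most $C\prod_i(1+C\|Z_i\|)\lesssim1$. Now use \eqref{frame}.
\end{proof}

\begin{proof}[Proof of \textup{(E1)}]
The spaces $(\R^n,d_J,\mu_J,0)$ converge to $(\R^n,d,\mu,0)$. By Theorem \ref{keith}, it is enough to prove \eqref{PI} in $(\R^n,d_J,\mu_J)$, uniformly in $J<\infty$, for a Lipschitz function $u$ with a continuous upper gradient $g$. Such a function is also Euclidean Lipschitz, and $|\xi\cdot\nabla u|\leq g\,N_J(\cdot,\xi)$ wherever $u$ is differentiable. Write
\[
\osc(B)=\int_B|u-u_B|\,d\mu_J.
\]

Let $10\kappa\leq\tau\leq\frac1{10}$ and $B=B(p,r)$. Choose a maximal $\tau r$-separated set $\{q_i\}\subset B$ and a maximal $\kappa r$-separated set $\{q'_m\}\subset2B$. Put $B_i=B(q_i,\tau r)$ and $B'_m=B(q'_m,2\kappa r)$. We claim that
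\begin{equation}\label{recursion}
\osc(B)\leq C\sum_i\osc(B_i)+C_\tau\sum_m\osc(B'_m)+C_\tau r\int_{2B}g\,d\mu_J,
\end{equation}
where $C\lesssim1$, and $C_\tau$ may depend on $\tau$ but not on $\kappa$ or $J$.

To prove the claim, we use the coordinates $r^{-1}A^{-1}(q-p)$, divide the metric by $r$, and multiply the measure by a constant. In effect, we may assume that $p=0$, $r=1$, $A=I$ and $\rho_j(p)=1$.

Each maximal small block meeting $2B$ lies in some $B'_m$. Define $\bar u=u_{B'_m}$ on that block, for one such $m$, and $\bar u=u$ elsewhere. Then
\begin{equation}\label{ubar}
\mathcal E:=\int_{2B}|u-\bar u|\,d\mu_J\leq\sum_m\osc(B'_m).
\end{equation}

Fix a smooth $\beta$ supported in $\frac\tau4B_E$, with $0\leq\beta\lesssim\tau^{-n}$ and $\int\beta\,dq=1$. Put $\beta_i=\beta(\cdot-q_i)$ and $c_i=\int\bar u\beta_i\,dq$. We apply \eqref{saturated} to $|\bar u-u_{B_i}|\mathbf 1_{(\spt\beta_i)^*}$, and use \eqref{sandwich} and \eqref{volume}. This gives
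\begin{equation}\label{local}
\mu_J(B_i)\,|c_i-u_{B_i}|\lesssim\int_{B_i}|\bar u-u_{B_i}|\,d\mu_J\leq\osc(B_i)+\mathcal E.
\end{equation}

Next we compare $c_i$ with $c_1$. We have $\beta_i-\beta_1=\xi\cdot\nabla f$, where
\[
\xi=q_1-q_i,\qquad f(q)=\int_0^1\beta(q-q_1+t\xi)\,dt.
\]
By \eqref{flat}, $\|\xi\|\leq3$ and $\spt f\subset\frac98B_E\subset2B$. Also $|f|+|\nabla f|\leq C_\tau$. Let $V$ be the field of Lemma \ref{flow}. On $\Omega$ we have $N_J\geq N_{j^+}\sim\|\cdot\|$ and $\rho_{j^+}\sim1$, so
\[
\|V\|\lesssim N_J(\cdot,V)\lesssim\rho_J.
\]
For each maximal small block $H$, we have $\int_H(V-\xi)\cdot\nabla f\,dq=0$. Since $\bar u$ is constant on those blocks which meet $\spt f$, and $V$ is divergence-free,
\[
c_i-c_1=\int\bar u\,V\cdot\nabla f\,dq=\int(\bar u-u)\,V\cdot\nabla f\,dq-\int f\,V\cdot\nabla u\,dq.
\]
Therefore
\begin{equation}\label{transport}
|c_i-c_1|\leq C_\tau\Big(\mathcal E+\int_{2B}g\,d\mu_J\Big).
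\end{equation}
The balls $B_i$ cover $B$, and there are at most $C_\tau$ of them. Moreover,
\[
\osc(B)\leq2\int_B|u-c_1|\,d\mu_J\leq2\sum_i\big[\osc(B_i)+\mu_J(B_i)\,|u_{B_i}-c_1|\big].
\]
Now \eqref{recursion} follows from \eqref{ubar}, \eqref{local} and \eqref{transport}.

We return to the original coordinates. For $\eta>0$, let
\[
\Theta=\sup_{B=B(p,r)}\frac{\osc(B)}{r\int_{3B}(g+\eta)\,d\mu_J},
\]
which is finite because $u$ is Lipschitz. The balls $3B_i$ and $3B'_m$ lie in $3B$. By doubling, each of the two families has overlap $\lesssim1$. So \eqref{recursion} implies, after enlarging the constants,
\[
\Theta\leq C\tau\,\Theta+C_\tau\kappa\,\Theta+C_\tau.
\]
We first fix $\tau\leq\frac1{10}$ with $C\tau\leq\frac14$, and then $\kappa\leq\tau/10$ with $C_\tau\kappa\leq\frac14$. These choices depend only on $E$ and its coordinates, so they can be made before the construction starts. We obtain $\Theta\leq2C_\tau$, and \eqref{PI} follows on letting $\eta\to0$.
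\end{proof}

\subsection{Differentiability}

We now work in $(\R^n,d,\mu)$, and use Lemma \ref{balls} with $J=\infty$.

\begin{proof}[Proof of \textup{(E3)}]
Since $\|P_0\|=1$ and $d\geq d_0$, the map $\pi\colon(\R^n,d)\to F$ is $1$-Lipschitz. If $\|v\|_F=1$, then the point $q=p+rA(v,0)$ satisfies $\pi(q)-\pi(p)=rv$, and $d(p,q)=(1+o(1))r$ as $r\to0$ by \eqref{flat}. Hence
\[
\Lip(\theta\circ\pi)\equiv\|\theta\|_{F^*},\qquad\theta\in F^*.
\]
So differentials relative to $\pi$ are unique, and $\Lip u=\|Du\|_{F^*}$ wherever $Du$ exists. It remains to prove existence.

Let $p$ be as in Lemma \ref{generic}. Lemma \ref{balls} with $r=d(p,q)$ gives $q-p=L_j(p)\zeta$ with $\|\zeta\|\leq2r$, where $j\to\infty$ as $q\to p$. Since $L_j(p)$ preserves the $x$-coordinates,
\[
q-p=P_{\gamma(p)}\big(\pi(q)-\pi(p),0\big)+o(d(p,q)).
\]
Thus every smooth function on $\R^n$ is differentiable relative to $\pi$ at $p$.

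Now let $u$ be $1$-Lipschitz for $d$. The function $\inf_q[u(q)+2d_j(\cdot,q)]$ is $2$-Lipschitz for $d_j$, and it differs from $u$ by at most $4\delta_j$, by \eqref{tail}. Since $N_j$ is continuous and periodic, a sufficiently fine mollification $u_j$ of this function is $3$-Lipschitz for $d_j$, and hence for $d$. We thus obtain smooth functions $u_j\to u$, uniformly, with $\|Du_j\|_{F^*}\leq3$ almost everywhere.

Fix a large ball $B_0$. By weak compactness and Mazur's lemma, we may pass to convex combinations and assume that $Du_j\to\omega$ in $L^2(B_0,\mu;F^*)$. Apply \eqref{PI} to $u_j-\theta\circ\pi$ and let $j\to\infty$. For every $\theta\in F^*$ and every ball $B$ of radius $r$ with $\lambda B\subset B_0$, the function $w=u-\theta\circ\pi$ satisfies
\[
\fint_B|w-w_B|\,d\mu\lesssim r\fint_{\lambda B}\|\omega-\theta\|_{F^*}\,d\mu.
\]
If $p$ is a Lebesgue point of $\omega$ and $\theta=\omega(p)$, then the mean oscillation of $w$ on $B(p,2r)$ is $o(r)$. As $w$ is Lipschitz and $\mu$ is doubling, the oscillation of $w$ on $B(p,r)$ is also $o(r)$. So $Du(p)$ exists and equals $\omega(p)$.
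\end{proof}

\begin{proof}[Proof of \textup{(E4)}]
Suppose that $\mu(S)>0$ and that $f\colon(S,d)\to\R^M$ is bi-Lipschitz. Extend $f$ to a Lipschitz map on $(\R^n,d)$. Choose a density point $p\in S$ at which all components of $f$ are differentiable.

Fix $w\in\R^l$ with $\|(0,w)\|=1$. The points $q_r=p+rA(0,w)$ satisfy $\pi(q_r)=\pi(p)$ and $d(p,q_r)\sim r$. Hence $|f(q_r)-f(p)|=o(r)$. By \eqref{density}, there are $q'_r\in S$ with $d(q_r,q'_r)=o(r)$. Then $d(p,q'_r)\sim r$ but $|f(q'_r)-f(p)|=o(r)$, a contradiction. This completes the proof of Theorem \ref{examples}.
\end{proof}

\section{Strictly convex planes and rectifiability}\label{final}

\begin{proof}[Proof of Theorem \ref{plane}]
If the plane $E$ is not strictly convex, then $B_E$ has a facet. So $E$ tilts over $\R$, and Theorem \ref{examples} gives a purely unrectifiable PI space with unique tangent $E$.

Conversely, let $E$ be strictly convex, and let $X$ be a PI space whose unique tangent is almost everywhere $E$. By Theorem \ref{cheeger}, it suffices to consider one chart $(U,\varphi)$ of positive measure and dimension $k\geq1$. Proposition \ref{facet} excludes $k=1$.

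For almost every $p\in U$, Theorem \ref{submetry} shows that each blow-up at $p$ is a metric submersion $\varphi_\infty\colon E\to F$, where $F$ is a $k$-dimensional normed space. This map is Lipschitz and onto, so $k=2$. Wherever its derivative exists, the derivative is a limit of metric submersions and so maps $B_E$ onto $B_F$. Hence the Jacobian of $\varphi_\infty$ has absolute value $|B_F|/|B_E|$ almost everywhere.

As $\varphi_\infty(RB_E)=RB_F$, the area formula implies that almost every point of $RB_F$ has exactly one preimage in $RB_E$, for every $R>0$. Since $\varphi_\infty$ is an open map, it is injective. It follows that
\[
\liminf_{q\to p}\frac{|\varphi(q)-\varphi(p)|}{d(p,q)}>0.
\]
Indeed, if the quotient tended to zero along $q_i\to p$, then a blow-up at the scales $d(p,q_i)$ would vanish both at the origin and at a unit vector.

Thus almost all of $U$ is covered by the closed sets
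\[
K_m=\{p:|\varphi(q)-\varphi(p)|\geq d(p,q)/m\ \text{ for all }q\in B(p,1/m)\},\qquad m\geq1.
\]
Each $K_m$ is a countable union of Borel sets of diameter less than $1/m$, and $\varphi$ is bi-Lipschitz on each of these. Hence $X$ is rectifiable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} D. Bate. Characterising rectifiable metric spaces using tangent spaces. \emph{Invent. Math.}, 230:995--1070, 2022.

\bibitem{BL} D. Bate and S. Li. Characterizations of rectifiable metric measure spaces. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 50:1--37, 2017.

\bibitem{BBF} A. Braides, G. Buttazzo, and I. Fragal\`a. Riemannian approximation of Finsler metrics. \emph{Asymptot. Anal.}, 31, 2002.

\bibitem{Ch} J. Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.}, 9:428--517, 1999.

\bibitem{CK} J. Cheeger and B. Kleiner. Inverse limit spaces satisfying a Poincar\'e inequality. \emph{Anal. Geom. Metr. Spaces}, 3:15--39, 2015.

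\bibitem{CKS} J. Cheeger, B. Kleiner, and A. Schioppa. Infinitesimal structure of differentiability spaces, and metric differentiation. \emph{Anal. Geom. Metr. Spaces}, 4:104--159, 2016.

\bibitem{CGSW} G. Crippa, N. Gusev, S. Spirito, and E. Wiedemann. Failure of the chain rule for the divergence of bounded vector fields. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 17, 2017.

\bibitem{Da} G. C. David. Tangents and rectifiability of Ahlfors regular Lipschitz differentiability spaces. \emph{Geom. Funct. Anal.}, 25:553--579, 2015.

\bibitem{EL} S. Eriksson-Bique and E. Le Donne. Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincar\'e inequality. arXiv:2610.17863, 2026.

\bibitem{FO} K. F\"assler and T. Orponen. Metric currents and the Poincar\'e inequality. \emph{Calc. Var. Partial Differential Equations}, 58, 2019.

\bibitem{GP} N. Gigli and E. Pasqualetto. Equivalence of two different notions of tangent bundle on rectifiable metric measure spaces. \emph{Comm. Anal. Geom.}, 30, 2022.

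\bibitem{Ke} S. Keith. Modulus and the Poincar\'e inequality on metric measure spaces. \emph{Math. Z.}, 245:255--292, 2003.

\bibitem{KS} B. Kleiner and A. Schioppa. PI spaces with analytic dimension 1 and arbitrary topological dimension. \emph{Indiana Univ. Math. J.}, 66, 2017.

\bibitem{La} T. J. Laakso. Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality. \emph{Geom. Funct. Anal.}, 10:111--123, 2000.

\bibitem{LPR} D. Lu\v{c}i\'c, E. Pasqualetto, and T. Rajala. Non-Hilbertian tangents to Hilbertian spaces. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 153, 2023.

\bibitem{MR} M. Magnabosco and T. Rossi. Sub-Finsler Carnot groups do not satisfy the curvature-dimension condition. arXiv:2612.07494, 2026.

\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak. Convex integration for Lipschitz mappings and counterexamples to regularity. \emph{Ann. of Math. (2)}, 157:715--742, 2003.

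\end{thebibliography}

\end{document}
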